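# Local energy decay for wave operators with arbitrary time dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Metcalfe, Sterbenz and Tataru proved local energy decay, modulo finitely many exponentially growing solutions, for nontrapping asymptotically flat wave operators that are almost stationary, almost symmetric and nonresonant at zero frequency. We remove both smallness assumptions and give a necessary and sufficient condition in the same coefficient class: no limit of time translates of the operator has a nonzero bounded outgoing solution. We deduce an exponential trichotomy without symmetry, which settles the non-self-adjoint problem they left open. We also obtain local decay at rate $t^{-\theta}$ for every $\theta<1$.

## 1. Setting and results

### 1.1 Setting

On $\mathbb R^{1+3}$ consider
$$P=\partial_\alpha g^{\alpha\beta}\partial_\beta+b^\alpha\partial_\alpha+V=\Box+\partial_\alpha h^{\alpha\beta}\partial_\beta+b^\alpha\partial_\alpha+V,\qquad \Box=-\partial_t^2+\Delta ,$$
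with $g$ real symmetric and $b,V$ complex. Write $r=|x|$, $\partial=\nabla_{t,x}$, $\Omega_k=\{2^k\le\langle r\rangle<2^{k+1}\}$, and
$$\|P-\Box\|_{AF}=\sum_{k\ge0}\ \sup_{\mathbb R\times\Omega_k}\Big(\sum_{j\le2}\langle r\rangle^{j}|\partial^jh|+\sum_{j\le1}\langle r\rangle^{1+j}|\partial^jb|+\langle r\rangle^2|V|\Big).$$
We assume
$$\|P-\Box\|_{AF}\le M,\qquad g^{00}\le-1/M,\qquad (g^{ij})\ge 1/M. \tag{1}$$
Up to sign, this is the coefficient class of [MST].

Let $\mathcal E=\dot H^1\times L^2$ and $u[t]=(u(t),\partial_tu(t))$. Solutions are continuous in $\mathcal E$ unless stated otherwise, and $U(t,s)$ is the propagator of $Pu=0$. On a time interval $I$ put
$$\|u\|_{LE}=\sup_k2^{-k/2}\|u\|_{L^2(I\times\Omega_k)},\qquad \|f\|_{LE^*}=\sum_k2^{k/2}\|f\|_{L^2(I\times\Omega_k)},$$
$$\|u\|_{LE^1}=\|(\partial u,\langle r\rangle^{-1}u)\|_{LE},\qquad \|u\|_{X(I)}=\|u\|_{LE^1}+\sup_{t\in I}\|u[t]\|,\qquad Y(I)=LE^*+L^1L^2 .$$
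*Local energy decay* is the bound, uniform in $T$,
$$\|u\|_{X[0,T]}\le C\big(\|u[0]\|+\|Pu\|_{Y[0,T]}\big).\tag{LED}$$

### 1.2 Previous results

For nontrapping $P$, Metcalfe, Sterbenz and Tataru [MST] proved the following.

* If $P$ is stationary, (LED) holds if and only if there are no growing modes and no real resonances (Theorem 2.12).
* If $P$ is $\epsilon$-slowly varying and uniformly nonresonant at frequency zero, (LED) holds with $\|u[T]\|$ added on the right (Theorem 2.15).
* If $P$ is also $\epsilon$-almost symmetric, every solution grows exponentially or satisfies (LED), and the flow has an exponential trichotomy (Theorems 2.16 and 2.17).

They left the trichotomy for non-symmetric operators open, even in the stationary case (see the comment after their Theorem 2.13).

Later work treats damping. Kofroth [Ko] considers stationary operators. Kleinhenz and McNulty [KM] allow time-dependent nonnegative damping on a stationary metric. Arsenault and Tohaneanu [AT] allow slowly varying metrics, and ask how far slow variation can be weakened. There are also theories for operators that settle down to a stationary one at a specified rate [Hi], and for time-periodic, spatially compact perturbations [Ki]. I know of no earlier criterion for general time dependence.

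### 1.3 Results used

Besides standard local well-posedness, the proofs of Theorems 1–3 use four published results.

**(I)** ([MT]; [MST, Theorem 1.7].) If $\|P-\Box\|_{AF}$ is sufficiently small, (LED) holds with an absolute constant.

**(II)** ([MST, Theorem 2.11].) If $P$ satisfies (1) and is nontrapping in the sense of [MST, Definition 1.4], then (LED) holds with $\|\langle r\rangle^{-2}u\|_{LE}$ added on the right. The constant depends only on the asymptotic flatness and nontrapping parameters.

**(III)** ([MST, Propositions 2.1, 2.5, 2.10].) For stationary $Q$, set $Q_\omega=e^{-i\omega t}Qe^{i\omega t}$, acting on functions of $x$. Then $Q_\omega^{-1}$ is meromorphic in $\operatorname{Im}\omega<0$. A real $\omega_0$ is not a resonance (zero eigenvalues count as resonances) if and only if
$$\|(\nabla\phi,\omega\phi,\langle r\rangle^{-1}\phi)\|_{\mathcal{LE}}\lesssim\|f\|_{\mathcal{LE}^*},\qquad \phi=Q_\omega^{-1}f,$$
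uniformly for $\omega$ near $\omega_0$ in that half-plane. Here $\mathcal{LE},\mathcal{LE}^*$ are the fixed-time norms.

**(IV)** (Calderón; Coifman–Meyer [CM]; see also [St, Chapter VII].) If $a$ is Lipschitz and $m\in S^1_{1,0}$, then $\|[a,m(D)]\|_{L^2\to L^2}\lesssim\|\partial a\|_\infty$.

### 1.4 The class $\mathcal P$ and outgoing states

Fix $\psi\in C_c^\infty(\{r<2\})$ equal to $1$ for $r\le1$. For $R\ge2$ put
$$\psi_j(x)=\psi(2^{1-j}x/R)\quad(j=0,1,2),\qquad B=\{r<4R\},\qquad \mathcal C=\mathbb R\times B .$$
Let $\tilde P$ be obtained by multiplying $h,b,V$ by $1-\psi_0$. Then $\tilde P=P$ for $r\ge R$.

Fix a small absolute constant $c$. Let $\mathcal P=\mathcal P(M,R,H)$ consist of the operators that satisfy (1), $\|\tilde P-\Box\|_{AF}\le c$, and, for all $s\le T$,
$$\|u\|_{X[s,T]}\le H\big(\|u[s]\|+\|Pu\|_{Y[s,T]}+\|u\|_{L^2([s,T]\times B)}\big).\tag{HF}$$

**Every nontrapping operator of [MST], and its time reversal, lies in such a class**, with $M,R,H$ determined by its parameters. This follows from (II) for large $R$, because
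$$\|\langle r\rangle^{-2}u\|_{LE}\lesssim\|u\|_{L^2(I\times B)}+R^{-1}\|u\|_{LE^1}.$$
Nontrapping is used only through (HF).

Give $\mathcal P$ the weak-* $L^\infty$ topology of the coefficients. It is compact and metrizable (Section 2); fix a metric $d$. Let $P^s$ be the operator whose coefficients at $(t,x)$ are those of $P$ at $(t+s,x)$. A *limit operator* of $P$ is a limit of $P^{s_n}$ with $s_n\to+\infty$.

For functions on $\mathcal C$ write
$$\|f\|_0=\|f\|_{L^2(\mathcal C)},\qquad \|f\|_{0,\infty}=\sup_s\|f\|_{L^2([s,s+1]\times B)}.$$
Define $\|u\|_1$ and $\|u\|_{1,\infty}$ by applying these norms to $(u,\partial u)$.

**Definition.** Let $Q\in\mathcal P$, and let $G$ be the forward solution operator of $\tilde Q$. An *outgoing state* of $Q$ is a nonzero $u\in H^1_{loc}(\mathbb R^{1+3})$ with $Qu=0$, $\|u\|_{1,\infty}<\infty$, and
$$(1-\psi_2)u=GF:=\lim_{N\to\infty}G(1_{t>-N}F),\qquad F=-[Q,\psi_2]u.$$
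An *incoming state* is an outgoing state of the time reversal of $Q$.

Thus the exterior part of $u$ is the retarded field generated by its own values in the cylinder. The existence of the limit is proved in Section 3.

### 1.5 New results

We say that **(E) holds on an interval $J$** if there are $C,\alpha>0$ such that, for all $s\le T\le T'$ in $J$,
$$\|u\|_{X[s,T]}\le C\Big(\|u[s]\|+\|Pu\|_{Y[s,T']}+e^{-\alpha(T'-T)}\|u[T']\|\Big).\tag{E}$$
The case $T'=T$ is the two point estimate of [MST].

**Theorem 1.** *For $P\in\mathcal P$ the following are equivalent.*

(a) *No limit operator of $P$ has an outgoing state.*

(b) *(E) holds on $[0,\infty)$.*

(c) *There are $C,\alpha>0$ such that every solution with $Pu\in Y[0,\infty)$ either has $\liminf_{t\to\infty} e^{-\alpha t}\|u[t]\|>0$ or satisfies (LED) with $T=\infty$.*

*If these hold, there are projections $\Pi(t)$ of finite rank $\kappa(P)$ with $U(t,s)\Pi(s)=\Pi(t)U(t,s)$ and*
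$$\|U(s,t)\Pi(t)\|\le Ce^{-\alpha(t-s)},\qquad \|U(t,s)(1-\Pi(s))\|\le C\qquad(0\le s\le t).\tag{2}$$
*Homogeneous solutions with $\Pi(0)u[0]=0$ satisfy (LED). If their data are also supported in $\{r<\rho\}$, then for every $\theta<1$*
$$\|\langle t\rangle^\theta(u,\partial u)\|_{L^2([0,\infty)\times\{r<\rho\})}\le C_{\theta,\rho}\|u[0]\|.\tag{3}$$

*In particular, (LED) holds if and only if (a) holds and no finite energy solution of $Pu=0$ grows exponentially.*

**Theorem 2.** *Let $P$ and its time reversal lie in $\mathcal P$. Suppose no limit operator of $P$ has an outgoing or incoming state. Then there are complementary projections $\Pi^+(t),\Pi^0(t),\Pi^-(t)$ intertwined by the flow, with $\Pi^\pm$ of finite rank, such that for $0\le s\le t$*
$$\|U(s,t)\Pi^+(t)\|+\|U(t,s)\Pi^-(s)\|\le Ce^{-\alpha(t-s)},$$
$$\|U(t,s)\Pi^0(s)\|+\|U(s,t)\Pi^0(t)\|\le C.$$
*Homogeneous solutions with $\Pi^+(0)u[0]=0$ satisfy (LED).*

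For slowly varying operators, the hypothesis reduces to ordinary spectral theory.

**Theorem 3.**

(i) *A stationary $Q\in\mathcal P$ has an outgoing state if and only if it has a real resonance. If it has none, $\Pi$ can be taken independent of $t$. Its range is the sum of the generalized eigenspaces with $\operatorname{Im}\omega<0$, and consists of exponentially localized data.*

(ii) *Let $\mathcal K\subset\mathcal P$ be a compact set of stationary operators without real resonances. There is $\eta>0$ such that every $P\in\mathcal P$ with $d(P^s,\mathcal K)<\eta$ for all $s\ge0$ satisfies (E) on $[0,\infty)$ and (2), with constants depending only on $\mathcal K$ and $\mathcal P$. Moreover $\kappa(P)=\kappa(Q)$ whenever $Q\in\mathcal K$ and $d(P^s,Q)<\eta$ for some $s\ge0$.*

(iii) *Suppose also that the time reversals of $P$ and of the operators in $\mathcal K$ lie in $\mathcal P$, and that the latter have no real resonances. Then, for $\eta$ small, the conclusion of Theorem 2 holds with uniform constants. For $P\in\mathcal K$ the three projections can be taken independent of $t$.*

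**Relation to [MST].** If $P$ is $\epsilon$-slowly varying, the distance from $P^s$ to the operator frozen at time $s$ tends to zero with $\epsilon$, uniformly in $s$. So Theorem 3 applies to slowly varying operators whose frozen operators lie in $\mathcal K$, however large their non-symmetric part.

To recover Theorems 2.16 and 2.17 of [MST], let $\mathcal K$ consist of the symmetric stationary operators that lie in $\mathcal P$ together with their reversals and satisfy $\|\phi\|_{\dot H^1}\le K_0\|Q_0\phi\|_{\dot H^{-1}}$. This bound passes to weak-* limits, since for a test function $\phi$ the convergence of $Q_0\phi$ is strong in $\dot H^{-1}$. Hence $\mathcal K$ is compact and contains all limits, as $\epsilon\to0$, of translates of their operators. Its elements have no nonzero resonances by [MST, Theorem 2.6].

Slow variation is not needed even in Theorem 3. For example, one may add $W(t/\epsilon,x)$ to a nontrapping $Q\in\mathcal K$, for small $\epsilon$. Here $W$ is any bounded, spatially compactly supported, time-periodic potential of mean zero.

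The last sentence of Theorem 3(iii) settles the open problem in [MST]. One feature of the symmetric case does not survive: the ranks of $\Pi^\pm$ can differ (Section 7). Our constants come from compactness and are not effective.

**Origin of the ideas.** Condition (a) is an analogue of Favard's condition in limit operator theory [CL, Se] and in the theory of dichotomies [SS]. To use it here, the exterior propagator must decay in time faster than $t^{-1/2}$. We prove this by a space-time version of Mourre's differential inequality method [Mo, JMP]. The passage from $\ell^\infty$ to $\ell^2$ in Section 4 is in the spirit of Sjöstrand [Sj].

## 2. Preliminaries

Local theory gives $\|U(t,s)\|\le Ce^{C|t-s|}$ uniformly under (1). Suppose $P_n\to P$ weak-*, the data converge weakly in $\mathcal E$, and the sources are fixed or converge weakly in $L^2$. Then the solutions satisfy
$$u_n\rightharpoonup u\ \text{ in }H^1_{loc},\qquad u_n\to u\ \text{ in }L^2_{loc},\qquad u_n[t]\rightharpoonup u[t]\ \text{ for each }t.\tag{4}$$
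Indeed, $g_n\to g$ in $C^1_{loc}$ and $b_n\to b$ locally uniformly. Rellich's theorem handles $V_nu_n$, and uniqueness identifies the limit.

By (4) and lower semicontinuity, (HF) is a closed condition. So $\mathcal P$ is compact and metrizable. It is translation invariant, and $s\mapsto P^s$ is continuous.

The next lemma is a variant of [MST, Section 7.1].

**Lemma 4.** *Given $\phi\in\mathcal E$ and $f\in Y[s,\infty)$, there is $v$ with $v[s]=\phi$, with $Pv-f$ supported in $\mathcal C$, and with*
$$\|v\|_{X[s,\infty)}+\|Pv-f\|_{L^2(t>s)}\lesssim\|\phi\|+\|f\|_Y .$$

*Proof.* Write $f=f'+f''$ with $f'\in LE^*$ and $f''\in L^1L^2$. Solve $\tilde P\tilde v=f$ with $\tilde v[s]=\phi$. For $j\ge0$ solve $Pv_j=1_{[s+j,s+j+1]}f''$, with $v_0[s]=\phi$ and $v_j[s]=0$ otherwise. Let $\eta_j(t)$ decrease smoothly from $1$ to $0$ on $[s+j+1,s+j+2]$. For $v=(1-\psi_2)\tilde v+\psi_2\sum_j\eta_jv_j$ we have
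$$Pv-f=-\psi_2f'-[P,\psi_2]\tilde v+\sum_j[P,\psi_2\eta_j]v_j .$$
Apply (I) to $\tilde v$ and the local energy estimate to each $v_j$, and sum. ∎

## 3. Time decay of the exterior propagator

**Proposition 5.** *Let $\|P-\Box\|_{AF}\le c$, let $G$ be the forward solution operator of $P$, and let $\chi\in C_c^\infty(\mathbb R^3)$. Put $K=(\chi G\chi,\chi\partial G\chi)$. For every $\sigma\in(0,1)$,*
$$K=\sum_{j\ge0}K_j,\qquad \|K_j\|_{L^2\to L^2}\le C_{\sigma,\chi}2^{-\sigma j}.$$
*The kernel of $K_0$ is supported in $0\le t-s\le2$. For $j\ge1$, that of $K_j$ is supported in $2^{j-1}\le t-s\le2^{j+1}$.*

*Proof.* Here $\|\cdot\|$ is the $L^2(\mathbb R^4)$ norm, and $a=\sigma/2\in(0,\frac12)$. For $0<\varepsilon\le1$ set
$$P_\varepsilon=e^{-\varepsilon t}Pe^{\varepsilon t},\qquad \Lambda=(\varepsilon^2-\partial_t^2-\Delta)^{1/2},\qquad q=(q_0,\dots,q_3)=(\partial_t+\varepsilon,\nabla).$$
Let $\mathcal H^s$ have norm $\|\Lambda^sw\|$. Constants are independent of $\varepsilon$ unless stated otherwise. The main task is to prove
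$$\|\partial_\gamma(\chi P_\gamma^{-1}\chi)\|_{L^2\to H^1}\lesssim\gamma^{\sigma-1},\qquad 0<\gamma\le1.\tag{5}$$

**Step 1: bounds for $P_\varepsilon^{-1}$.** Define
$$\|w\|_{\mathsf X}=\|w\|_{LE^1}+\varepsilon^{1/2}\|\Lambda w\|,\qquad \|w\|_{\mathsf Z}=\|w\|_{LE}+\varepsilon^{1/2}\|w\|.$$
The dual norm $\|F\|_{\mathsf Z^*}$ is equivalent to $\inf_{F=F_1+F_2}(\|F_1\|_{LE^*}+\varepsilon^{-1/2}\|F_2\|)$. Splitting at $r=1/\varepsilon$ and using Hardy's inequality gives
$$\|\langle r\rangle^{-a}w\|\lesssim\varepsilon^{a-\frac12}\|w\|_{\mathsf Z},\qquad \|\langle r\rangle^{-a}(\partial w,\langle r\rangle^{-1}w)\|\lesssim\varepsilon^{a-\frac12}\|w\|_{\mathsf X}.\tag{6}$$

For $f\in C_c^\infty$, apply (I) to $u=Gf$ on $(-\infty,T]$ and take the norm in $L^2(2\varepsilon e^{-2\varepsilon T}dT)$. Use Minkowski's inequality for the $LE^*$ part of $f$ and Young's inequality for the $L^1L^2$ part. Since $\|q_0w\|_{L^2_t}^2=\|\partial_tw\|_{L^2_t}^2+\varepsilon^2\|w\|_{L^2_t}^2$, we obtain
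$$\|e^{-\varepsilon t}u\|_{\mathsf X}\lesssim\|e^{-\varepsilon t}f\|_{\mathsf Z^*}.$$

The same argument applies backward in time to $P^*$, which is also a small AF perturbation. So both $P_\varepsilon$ and $P_\varepsilon^*$ have right inverses bounded from $\mathsf Z^*$ to $\mathsf X$. By duality, both are injective on $H^1$. Throughout, an inverse means the unique $H^1$ solution for an $L^2$ source. In particular $P_\varepsilon^{-1}=e^{-\varepsilon t}Ge^{\varepsilon t}$.

**Step 2: multipliers and commutators.** Let $\mathcal M^k$ be the class of Fourier multipliers on $\mathbb R^4$ with $|\partial_\zeta^\nu m(\zeta)|\lesssim_\nu(|\zeta|+\varepsilon)^{k-|\nu|}$. Then $[\mathcal M^k,x_j]\subset\mathcal M^{k-1}$. Say that an operator has *order $l$* if it is bounded $\mathcal H^s\to\mathcal H^{s-l}$ whenever $s$ and $s-l$ both lie in $\{-1,0,1\}$. We need four facts.

*(F1) If $|f|+\langle r\rangle|\partial f|\le1$, multiplication by $f$ has order $0$.* This follows from Hardy's inequality and duality.

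*(F2) If $|\partial f|\le1$ and $m\in\mathcal M^k$ with $k\in\{0,-1\}$, then $[f,m]$ has order $k-1$.* By (IV) and scaling, $[f,\mathcal M^1]$ is bounded on $L^2$. For $p,p'\in\{\varepsilon,\partial_0,\dots,\partial_3\}$ use
$$p[f,m]=[f,pm]+[p,f]m,\qquad p[f,m]p'=[f,pmp']+[p,f]mp'+pm[p',f],$$
and take adjoints.

*(F3) If $|\partial^2f|\le1$ and $m,\tilde m\in\mathcal M^0$, then $[[f,m],\tilde m]$ has order $-2$.* Scale to $\varepsilon=1$, and let $S_\lambda$ be inhomogeneous Littlewood–Paley projections. By Schur's test it suffices to show
$$\|S_\lambda[[f,m],\tilde m]S_{\lambda'}\|\lesssim\max(\lambda,\lambda')^{-2}.$$
If the frequencies are not comparable, this follows from the same bound for $S_\lambda fS_{\lambda'}$. If they are comparable, localize $m,\tilde m$ to frequency about $\lambda$, and call the resulting kernels $k,\tilde k$. The double commutator applied to $w$ at $z$ is
$$\iint k(y)\tilde k(y')\big(f(z)-f(z-y)-f(z-y')+f(z-y-y')\big)w(z-y-y')\,dy\,dy'.$$
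The bracket is $O(|y||y'|)$, which gives $O(\lambda^{-2})$.

*(F4) If $m\in\mathcal M^{-j}$, $j\in\{0,1\}$, and $-\frac32<s<\frac32-j$, then $\langle r\rangle^sm\langle r\rangle^{-s-j}$ is bounded on $L^2$.* Away from $x=0$, the kernel of $m$ has $L^1_t$ norm $O(|x|^{j-3})$. Hence
$$\|1_{\Omega_k}m1_{\Omega_l}\|\lesssim2^{\frac32(k+l)-(3-j)\max(k,l)}.$$
For $|k-l|\le1$ this follows instead from Plancherel or Hardy. Now apply Schur's test.

**Step 3: the conjugate operator.** Summing over repeated spatial indices, define
$$m_j=2q_0\partial_j\Lambda^{-2}\in\mathcal M^0,\qquad n=2q_0\Lambda^{-2}\in\mathcal M^{-1},\qquad m'=[m_j,x_j]\in\mathcal M^{-1},$$
$$A=x_jm_j=m_jx_j-m',\qquad A'=A+n,\qquad \delta T=TA-A'T=[T,A]-nT.$$
Note that $[\mathcal M^k,A]\subset\mathcal M^{k-1}$. The multipliers $q,m_j,n$ and those derived from them are homogeneous in $(\zeta,\varepsilon)$, so $\partial_\varepsilon$ also lowers their class by one. Split
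$$P_\varepsilon=\Box_\varepsilon+\mathsf H+\mathsf L,\qquad \Box_\varepsilon=\Delta-q_0^2,\qquad \mathsf H=q_\alpha h^{\alpha\beta}q_\beta,\qquad \mathsf L=b^\alpha q_\alpha+V.$$

*The flat part.* Since $\Delta+q_0^2=-\Lambda^2+2\varepsilon q_0$,
$$\delta\Box_\varepsilon=2\partial_jm_j-n\Box_\varepsilon=-2q_0+4\varepsilon q_0^2\Lambda^{-2}=\partial_\varepsilon\Box_\varepsilon+O_{L^2\to L^2}(\varepsilon).\tag{7}$$

*The metric part.* For a component $h$ put $f_j=x_jh$. Then $|\partial f_j|+|\partial^2(x_kf_j)|\lesssim c$. We have
$$[h,A]=[f_j,m_j]+m'h,\qquad [m'h,A]=m'[h,A]+[m',A]h,$$
$$\begin{aligned}[[f_j,m_j],A]={}&[f_j,[m_j,x_k]]m_k+[[x_kf_j,m_j],m_k]\\&+[m_j,x_k][f_j,m_k]+[m_k,x_k][f_j,m_j].\end{aligned}$$
By (F1)–(F3), the operators
$$h,\qquad [h,A],\qquad [[h,A],A],\qquad \partial_\varepsilon[h,A]$$
have orders $0,-1,-2,-2$ respectively, with norms $O(c)$.

Apply one or two of the operations $\delta,\partial_\varepsilon$ to $\mathsf H$. By Leibniz's rule each term is $pTp'$, where $T$ is in this list with order $l$, and $p\in\mathcal M^k$, $p'\in\mathcal M^{k'}$ with $k,k'\le1$. After one operation $k+l+k'=1$; after two, $k+l+k'=0$. In the mapping properties below, all intermediate Sobolev indices therefore lie in $\{-1,0,1\}$. With
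$$\mathsf E=\delta\mathsf H-\partial_\varepsilon\mathsf H,$$
we conclude that
$$\mathsf E\text{ has order }1\text{ with norm }O(c),\qquad \delta\mathsf E\text{ and }\partial_\varepsilon\mathsf E\text{ are bounded on }L^2.\tag{8}$$

*The lower order part.* We claim that
$$\langle r\rangle^a(\delta\mathsf L)\langle r\rangle^a\text{ is bounded on }L^2.\tag{9}$$
Suppressing the index $\alpha$,
$$\delta V=(x_jV)m_j-m_j(x_jV)+(m'-n)V,$$
$$\delta(bq)=b[q,A]+(m'-n)\big(qb-(\partial b)\big)+[x_jb,m_j]q.$$
Except for the last, each term has one of the forms
$$O(\langle r\rangle^{-1})\mathcal M^0,\qquad \mathcal M^0O(\langle r\rangle^{-1}),\qquad \mathcal M^{-1}O(\langle r\rangle^{-2}).$$
These are covered by (F4), as $a<\frac12$.

The last term is a sum of operators $T=[f,m]q$ with $m\in\mathcal M^0$ and $|f|+\langle r\rangle|\partial f|\lesssim1$. By (F1) and (F2), $T$ is bounded on $L^2$, and so are
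$$x_kT=[x_kf,m]q+[m,x_k]fq,$$
$$Tx_k=[x_kf,m]q+f[m,x_k]q+[f,m][q,x_k].$$
By interpolation, $\langle r\rangle^{1/2}T\langle r\rangle^{1/2}$ is bounded. This proves (9).

**Step 4: the differential inequality.** Fix $\gamma\in(0,1]$. For $\gamma\le\varepsilon\le1$ let
$$\mathsf T=P_\varepsilon+(\varepsilon-\gamma)\mathsf E,\qquad \Gamma=\mathsf T^{-1}.$$
By (8), $\varepsilon\mathsf E$ and $\varepsilon\mathsf E^*$ map $\mathsf X\to\mathsf Z^*$ with norm $O(c)$. Step 1, a Neumann series and duality show that $\Gamma$ exists and
$$\|\Gamma\|_{\mathsf Z^*\to\mathsf X}+\|\Gamma\|_{\mathsf X^*\to\mathsf Z}\lesssim1.\tag{10}$$
By the choice of $\mathsf E$,
$$\Xi:=\partial_\varepsilon\mathsf T-\delta\mathsf T=(\partial_\varepsilon-\delta)\Box_\varepsilon+(b^0-\delta\mathsf L)+(\varepsilon-\gamma)(\partial_\varepsilon-\delta)\mathsf E .$$
So (6)–(9) give
$$\|\Xi\|_{\mathsf Z\to\mathsf Z^*}\lesssim\varepsilon^{2a-1}.\tag{11}$$

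Let $D=\partial_\gamma P_\gamma$. This is a first order differential operator independent of $\varepsilon$. Since $\partial_t+\gamma\in\mathcal M^1$ uniformly, the computations of Step 3 show that $D$ has order $1$ and $\delta D$ is bounded on $L^2$. Hence
$$\|D\|_{\mathsf X\to\mathsf Z^*}+\|D\|_{\mathsf Z\to\mathsf X^*}+\|\delta D\|_{\mathsf Z\to\mathsf Z^*}\lesssim\varepsilon^{-1}.\tag{12}$$
Multiplication by $\chi$ is bounded $L^2\to\mathsf X^*\cap\mathsf Z^*$ and $\mathsf X\to H^1$. By (F4) and (6),
$$\|\chi A\|_{\mathsf X\to H^1}+\|A'\chi\|_{L^2\to\mathsf Z^*}\lesssim\varepsilon^{a-1/2}.\tag{13}$$

We next justify commuting the unbounded operator $A$ with $\Gamma$. Fix $\varepsilon$. Conjugation by $e^{i\xi\cdot x}$ only shifts the multipliers, so it changes $\mathsf T$ by $O(|\xi|)$ as a map $H^1\to L^2$. Taking difference quotients at $\xi=0$ shows that $\langle r\rangle F\in L^2$ implies $\langle r\rangle\Gamma F\in H^1$. For such $F$ we have $A\Gamma F\in H^1$ and
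$$\mathsf TA\Gamma F=A'F+(\delta\mathsf T)\Gamma F\in L^2.$$
Therefore $\Gamma(\delta\mathsf T)\Gamma=A\Gamma-\Gamma A'$ on these functions, and
$$\partial_\varepsilon\Gamma=-A\Gamma+\Gamma A'-\Gamma\Xi\Gamma .$$

For $\Phi(\varepsilon)=\chi\Gamma D\Gamma\chi$ it follows that
$$\Phi'=\chi\big(-A\Gamma D\Gamma+\Gamma D\Gamma A'-\Gamma(\delta D)\Gamma-\Gamma\Xi\Gamma D\Gamma-\Gamma D\Gamma\Xi\Gamma\big)\chi .$$
By (10)–(13), every term is $O(\varepsilon^{2a-2})$ from $L^2$ to $H^1$. Here use $\Gamma:\mathsf X^*\to\mathsf Z$ for the factors to the right of $\Xi$ or $\delta D$, and $\Gamma:\mathsf Z^*\to\mathsf X$ for all the others.

Finally $\Phi(1)=O(1)$ and $\Phi(\gamma)=-\partial_\gamma(\chi P_\gamma^{-1}\chi)$. Integrating from $\gamma$ to $1$ proves (5).

**Step 5: conclusion.** By (5) and Step 1, the operator with kernel $(t-s)e^{-\gamma(t-s)}K(t,s)$ has norm $O(\gamma^{\sigma-1})$. Multiplying a kernel by $\varphi(t-s)$ costs at most a constant times $\|\hat\varphi\|_{L^1}$, because the result is a superposition of conjugations by $e^{i\omega t}$.

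Define $K_j$ by a smooth dyadic partition of unity in $t-s$. For $j\ge1$ take $\gamma=2^{-j}$. The required factor is $\gamma\varphi(\gamma(t-s))$ with a fixed $\varphi\in C_c^\infty$, so $\|K_j\|\lesssim\gamma^\sigma$. For $K_0$, use the boundedness of $K$ from (I). ∎

From now on $G$ and $K$ belong to $\tilde P$, $\chi=1$ on $B$, and $\frac12<\theta<\sigma<1$ are fixed.

If $F$ is supported in $\mathcal C$, the norm of $K_jF$ on a unit time interval is $O(2^{(1/2-\sigma)j})\|F\|_{0,\infty}$. Since $\chi$ is arbitrary, $GF$ exists in $H^1_{loc}$ whenever $\|F\|_{0,\infty}<\infty$. On each bounded open set $O\subset\mathbb R^4$, uniformly over $\mathcal P$,
$$\|GF\|_{H^1(O)}\lesssim\|F\|_{0,\infty},\qquad \|G(1_{t<-N}F)\|_{H^1(O)}\lesssim N^{\frac12-\sigma}\|F\|_{0,\infty}.\tag{14}$$

## 4. Outgoing states and the estimate (E)

A *forward solution* is a solution on $\mathbb R^{1+3}$ that vanishes for $t\ll0$ and has $f=Pu\in L^2_{loc}$ supported in $\mathcal C$. It satisfies
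$$(1-\psi_2)u=GF,\qquad F=(1-\psi_2)f-[P,\psi_2]u.\tag{15}$$
An outgoing state satisfies (15) with $f=0$.

For $L\ge1$, call a bounded smooth function $\mu(t)>0$ an *$L$-weight* if
$$|\mu'|+|\mu''|\le10\mu/L,\qquad \mu(t)\le10\big(1+(t-s)/L\big)^\theta\mu(s)\quad(s\le t).$$

**Lemma 6.** *Let $u$ be a forward solution or an outgoing state, and let $\mu$ be an $L$-weight. Suppose $\mathcal N=\|\mu(u,\partial u)\|_0+\|\mu f\|_0<\infty$. Put*
$$v=\psi_2\mu u+(1-\psi_1)G(\mu F).$$
*Then $Pv$ is supported in $\mathcal C$, and*
$$\|(v,\partial v)-\mu(u,\partial u)\|_0+\|Pv-\mu f\|_0\lesssim L^{-\sigma}\mathcal N.$$
*If $u$ vanishes for $t<s$, so does $v$.*

*Proof.* Partition time into intervals of length $2^{j-2}$. Under $K_j$ each interval interacts with $O(1)$ intervals, all to its right if $j\ge1$. If $2^j\le L$, then $\mu$ is constant on an interacting pair up to relative error $O(2^j/L)$. Otherwise the ratio of its later to its earlier values is $O((2^j/L)^\theta)$. Thus
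$$\|\mu K\mu^{-1}-K\|\lesssim\sum_{2^j\le L}\frac{2^j}{L}2^{-\sigma j}+\sum_{2^j>L}\Big(\frac{2^j}L\Big)^\theta2^{-\sigma j}\lesssim L^{-\sigma}.$$
Hence $e=G(\mu F)-\mu GF$ satisfies $\|e\|_1\lesssim L^{-\sigma}\mathcal N$. By (15),
$$v=\mu u+(1-\psi_1)e,\qquad Pv=\mu f+[P,\mu](\psi_2u)-[P,\psi_1]e .$$
These identities give the estimate. The last assertion is causality. ∎

For an interval $J$, let **(A$_J$)** denote the estimate
$$\|u\|_1\lesssim\|Pu\|_0+\|1_{t\notin J}u\|_0$$
for all forward solutions that vanish to the left of $J$ and have $\|u\|_1+\|Pu\|_0<\infty$.

**Lemma 7.** *(A$_J$) implies (E) on $J$. The constants depend only on $\mathcal P$ and the constant in (A$_J$).*

*Proof.* Apply (A$_J$) to the function $v$ of Lemma 6. For $L$ large the errors are absorbed. For the same class of $u$ and every $L$-weight, this gives
$$\|\mu(u,\partial u)\|_0\lesssim\|\mu Pu\|_0+\|\mu1_{t\notin J}u\|_0.\tag{16}$$

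Now let $Pu=f$ on $[s,T']\subset J$, and extend $f$ by zero. Let $v$ be given by Lemma 4 for $(u[s],f)$. Let $v'$ be given by Lemma 4 at time $T'$ for $((u-v)[T'],0)$. Define $w$ to be $0$ before $s$, $u-v$ on $[s,T']$, and $v'$ after $T'$. It is a forward solution to which (16) applies.

Take $\mu=(1+e^{(t-T)/L})^{-1}$ and $\alpha=1/L$. The right side of (16) for $w$ is then bounded by the right side of (E), while $\mu\ge\frac12$ on $[s,T]$. Applying (HF) to $w$ on $[s,T]$ and adding back $v$ proves (E). ∎

**Proposition 8.** *Let $\mathcal K\subset\mathcal P$ be a compact set of operators without outgoing states. There is $\eta>0$ such that (E) holds on $J$, with uniform constants, whenever $P\in\mathcal P$ and $d(P^s,\mathcal K)<\eta$ for all $s\in J$.*

*Proof.* Put $\mu_{t_0}=\langle(t-t_0)/L\rangle^{-\theta}$. This is an $L$-weight, and it is square integrable because $\theta>\frac12$.

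*Step 1.* Let $u$ be a forward solution with $\|u\|_{1,\infty}+\|Pu\|_{0,\infty}<\infty$. Apply (HF) to the function $v$ of Lemma 6 with $\mu=\mu_{t_0}$. Fix $L$ large, absorb the errors, and take the supremum over $t_0$. This gives
$$\|u\|_{1,\infty}\lesssim\|Pu\|_{0,\infty}+\|u\|_{0,\infty}.\tag{17}$$

*Step 2.* We claim that for small $\eta$, uniformly in $P$, $J$ and such $u$,
$$\|u\|_{1,\infty}\lesssim\|Pu\|_{0,\infty}+\|1_{t\notin J}u\|_{0,\infty}.\tag{18}$$
Otherwise there are $\eta_n\to0$ and $P_n,J_n,u_n$ with $\|u_n\|_{1,\infty}=1$ and right side tending to $0$. By (17), there is a unit interval $I_n$ with $\|u_n\|_{L^2(I_n\times B)}\gtrsim1$. For large $n$ it meets $J_n$. Translate so that $0\in I_n\cap J_n$. Along a subsequence, $P_n\to Q\in\mathcal K$.

By (14) and (15), $u_n$ is bounded in $H^1_{loc}$. Let $u$ be a weak limit along a subsequence. Then $Qu=0$ and $\|u\|_{1,\infty}\le1$, and $u\ne0$ by Rellich's theorem.

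The sources $F_n$ in (15) converge weakly in $L^2_{loc}$ to $F=-[Q,\psi_2]u$. For fixed $N$, (4) gives $G_n(1_{t>-N}F_n)\rightharpoonup G(1_{t>-N}F)$. By (14), the remainders are small as $N\to\infty$, uniformly in $n$. So $(1-\psi_2)u=GF$, and $u$ is an outgoing state of $Q$. This contradiction proves (18).

*Step 3.* Let $u$ be as in (A$_J$), and let $L$ be free again. Apply (18) to the function $v$ of Lemma 6:
$$\|(u,\partial u)\|_{L^2([t_0,t_0+1]\times B)}\lesssim\|\mu_{t_0}Pu\|_0+\|\mu_{t_0}1_{t\notin J}u\|_0+L^{-\sigma}\|\mu_{t_0}(u,\partial u)\|_0 .$$
Square and sum over $t_0\in\mathbb Z$, using $\sum_{t_0}\mu_{t_0}^2\lesssim L$:
$$\|u\|_1^2\lesssim L\big(\|Pu\|_0^2+\|1_{t\notin J}u\|_0^2\big)+L^{1-2\sigma}\|u\|_1^2 .$$
Since $\sigma>\frac12$, the last term is absorbed for large $L$. This proves (A$_J$), and Lemma 7 applies. ∎

The converse also holds.

**Proposition 9.** *If $P\in\mathcal P$ satisfies (E) on $[0,\infty)$, no limit operator of $P$ has an outgoing state.*

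*Proof.* Let $Q=\lim P^{s_n}$. Let $w$ be a forward solution for $Q$ that vanishes for $t\le s$ and has $\|w\|_1+\|Qw\|_0<\infty$. Solve $P^{s_n}w_n=Qw$ with zero data at time $s$. For large $n$, (E) and (HF) give
$$\|w_n\|_{H^1([s,T]\times B)}\lesssim\|Qw\|_0+e^{-\alpha(T'-T)}\|w_n\|_{L^2([s,T']\times B)} .$$
Let $n\to\infty$ using (4), then $T'\to\infty$, then $T\to\infty$. We obtain
$$\|w\|_1\lesssim\|Qw\|_0.\tag{19}$$

Suppose $u$ is an outgoing state of $Q$. Take $v$ from Lemma 6 with $\mu=\langle t/L\rangle^{-\theta}$. Let $\eta_N(t)$ increase smoothly from $0$ to $1$ on $[-N-1,-N]$. Then
$$v_N=\psi_2\eta_N\mu u+(1-\psi_1)G(\eta_N\mu F)$$
is a forward solution. Since $\mu(u,\partial u)\in L^2(\mathcal C)$ and $K$ is bounded, $\|v_N-v\|_1+\|Qv_N-Qv\|_0\to0$. So (19) holds for $v$, and Lemma 6 gives
$$\|\mu(u,\partial u)\|_0\lesssim L^{-\sigma}\|\mu(u,\partial u)\|_0.$$
For large $L$ this forces $u=0$ on $\mathcal C$. By (15), $u=0$ everywhere, a contradiction. ∎

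## 5. From (E) to an exponential splitting

Suppose (E) holds on $J$ with constants $C\ge1$ and $\alpha$. Choose $C_B$ with $\|u\|_{L^2(I\times B)}\le C_B\|u\|_{X(I)}$. Call a pair $(\lambda,\tau)$ *admissible* if
$$\lambda\ge\lambda_0:=2C+H(2+C_BC),\qquad e^{\alpha\tau}\ge4C\lambda .$$
Let $W_s$ be the spectral subspace of $|U(s+\tau,s)|$ for $(\lambda,\infty)$, and put $j_P(s)=\dim W_s$.

**Proposition 10.** *Let $J$ be a closed half-line or $\mathbb R$; if $J=\mathbb R$, assume $j_P$ is constant. Then there are finite rank projections $\Pi(t)$, intertwined by the flow, that satisfy the bounds (2) for $s\le t$ in $J$. If $j_P$ is constant on $J$, it equals their rank, and the constants depend only on $\mathcal P,C,\alpha,\lambda,\tau$. If $J=\mathbb R$, the projections are unique.*

*Proof.* All solutions here are homogeneous. Say that $u$ *expands at $s$* if $\|u[s+\tau]\|>\lambda\|u[s]\|$. Nonzero data in $W_s$ expand at $s$, and data in $W_s^\perp$ do not.

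*The function $j_P$ is bounded.* The map $u[s]\mapsto u\in H^1([s,s+\tau]\times B)$ is bounded uniformly in $s$. By Rellich's theorem, $\|u\|_{L^2([s,s+\tau]\times B)}\le\|u[s]\|$ on a subspace whose codimension is bounded uniformly in $s$. On that subspace (HF) gives $\|u[s+\tau]\|\le2H\|u[s]\|$, so it meets $W_s$ trivially.

*Expansion persists.* Suppose $u$ expands at $t-\tau\in J$. Apply (E) with $s=t-\tau$ and $T=t$, and absorb the initial term using $\lambda\ge2C$:
$$\|u[t']\|\ge(2C)^{-1}e^{\alpha(t'-t)}\|u[t]\|\qquad(t\le t'\in J).\tag{20}$$
In particular $u$ expands at $t$, by a factor of at least $2\lambda$. Thus $j_P$ is nondecreasing along the grid points $s\in\tau\mathbb Z$ with $[s,s+\tau]\subset J$. Being bounded, it is constant on the grid near an infinite end of $J$.

*Splitting on a finite interval.* Let $a<b$ be grid points with $[a,b+\tau]\subset J$ and $j_P(a)=j_P(b)$. Set
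$$W(t)=U(t,a)W_a,\qquad S(t)=U(t,b)W_b^\perp.$$
Persistence gives $W(t)\cap S(t)=0$. Counting dimensions gives $\mathcal E=W(t)\oplus S(t)$.

At a grid point $t\in(a,b]$, data in $W(t)$ expand by at least $2\lambda$ and data in $S(t)$ do not expand. For $\phi=w+z\in W(t)\oplus S(t)$,
$$\|U(t+\tau,t)\phi\|\ge2\lambda\|w\|-\lambda\|z\|\ge\lambda\|w\|-\lambda\|\phi\|.$$
So the projection $\Pi(t)$ onto $W(t)$ along $S(t)$ is uniformly bounded.

On $W$ we have (20). For a solution in $S$ and $a\le s\le b$, (E) gives
$$\|u[b]\|\le C\|u[s]\|+Ce^{-\alpha\tau}\lambda\|u[b]\|,$$
so $\|u[b]\|\le2C\|u[s]\|$. A second use of (E) gives $\|u[t]\|\lesssim\|u[s]\|$ for $s\le t\le b$. Local energy estimates fill in between grid points. Hence (2) holds on $[a,b]$, with constants independent of $a,b$.

*Passing to the limit.* Let $\Pi,\Pi'$ be two families intertwined by the flow and satisfying (2) on $[a,b]$. Then
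$$\Pi-\Pi'=\Pi(1-\Pi')-(1-\Pi)\Pi'.$$
Transporting the first product to time $b$ and the second to time $a$ gives
$$\|\Pi(t)(1-\Pi'(t))\|\lesssim e^{-\alpha(b-t)},\qquad \|(1-\Pi(t))\Pi'(t)\|\lesssim e^{-\alpha(t-a)} .$$
The first product vanishes if the kernels agree. The second vanishes if the ranges agree.

So our projections converge in norm when one endpoint tends to infinity with the other fixed, or when both do. The same bounds give uniqueness on $\mathbb R$. Extend the limit by the flow to the remaining bounded part of $J$. If $j_P$ is constant, that part can be taken of length at most $2\tau$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.**

(a)⇒(b). The set $\mathcal K$ of limit operators is compact, and $d(P^s,\mathcal K)\to0$ as $s\to\infty$. Proposition 8 gives (E) on some $[T_*,\infty)$. Local energy estimates extend it to $[0,\infty)$.

(b)⇒(a) is Proposition 9.

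(b)⇒(c). If $\liminf e^{-\alpha t}\|u[t]\|=0$, let $T'\to\infty$ in (E) along a sequence realizing the lower limit.

(c)⇒(b). Let $J=[0,\infty)$, and let $u$ be as in (A$_J$). By (HF), $u$ has bounded energy. So the second alternative in (c) holds, which proves (A$_J$). Apply Lemma 7.

Assume now that (a)–(c) hold. Proposition 10 gives (2). Homogeneous solutions in $\ker\Pi$ are bounded, so they satisfy (LED) by (c).

For (3) we may assume $\theta>\frac12$. We may also enlarge $R$, since (b) and (c) do not involve it. Let $\eta_0(t)$ increase from $0$ to $1$ on $[0,1]$. For $R$ large, $\eta_0u$ is a forward solution with $\|\eta_0u\|_1<\infty$. Its source is supported in $[0,1]\times B$ and has norm $O(\|u[0]\|)$. Apply (16) with the $L$-weights $\langle t/L\rangle^\theta\langle t/N\rangle^{-\theta}$, $N\ge L$, and let $N\to\infty$.

If in addition no solution grows exponentially, then $\Pi=0$. A solution whose source is supported in $[0,T]$ is then bounded, and (c) gives (LED). Conversely, (LED) implies (c) and excludes growth. ∎

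**Proof of Theorem 2.** Let $\Pi$ be given by Theorem 1. Apply Propositions 8 and 10 to the time reversal of $P$ on a half-line $(-\infty,-T_*]$, and extend by the flow. This gives finite rank projections $\check\Pi(t)$, intertwined by the flow, with
$$\|U(t,s)\check\Pi(s)\|\lesssim e^{-\alpha(t-s)},\qquad \|U(s,t)(1-\check\Pi(t))\|\lesssim1\qquad(0\le s\le t).$$
Letting $t\to\infty$ in $\Pi(s)\check\Pi(s)=U(s,t)\Pi(t)U(t,s)\check\Pi(s)$ shows that $\Pi\check\Pi=0$. Hence
$$\Pi^+=\Pi,\qquad \Pi^-=\check\Pi(1-\Pi),\qquad \Pi^0=(1-\check\Pi)(1-\Pi)$$
are complementary projections. The range of $\Pi^0$ lies in $\ker\Pi\cap\ker\check\Pi$, so all the bounds follow. ∎

**Proof of Theorem 3.**

(i) Suppose $Q$ has no real resonance, and let $u$ be as in (A$_{\mathbb R}$). By (HF), $u$ has bounded energy. So its Fourier–Laplace transform lies in $H^1$ for $\operatorname{Im}\omega=-\gamma<0$.

Fix $N$. For small $\gamma$, (III) holds uniformly in $|\operatorname{Re}\omega|\le N$. For $|\operatorname{Re}\omega|>N$ use $|\hat u|\le N^{-1}|\omega\hat u|$. Applying Plancherel and letting $\gamma\to0$ gives
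$$\|u\|_0\le C_N\|Qu\|_0+N^{-1}\|\partial_tu\|_0 .$$
For large $N$, (HF) now yields (A$_{\mathbb R}$). By Lemma 7 and Proposition 9, $Q$ has no outgoing state.

Conversely, suppose $Q$ has no outgoing state. Proposition 8 gives (E) on $\mathbb R$. Apply it to $u=e^{i\omega t}\phi$ with $\phi\in H^1$ and $\operatorname{Im}\omega=-\gamma$, taking $s\to-\infty$, $T=0$ and $T'=1/\gamma$:
$$\|u[0]\|+\gamma^{-\frac12}\|(\nabla\phi,\omega\phi,\langle r\rangle^{-1}\phi)\|_{\mathcal{LE}}\lesssim\gamma^{-\frac12}\|Q_\omega\phi\|_{\mathcal{LE}^*}+e^{-\alpha/\gamma}\|u[0]\|.$$
For small $\gamma$ the last term is absorbed. By (III), there are no real resonances.

In this case $j_Q$ is constant. Proposition 10 on $\mathbb R$ gives a unique family $\Pi$, which is therefore independent of $t$. Its range is finite dimensional, invariant and exponentially expanding. So it is spanned by generalized eigenvectors with $\operatorname{Im}\omega<0$. Conversely, any such vector $\phi$ decays backward in time, so
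$$\|(1-\Pi)\phi\|\lesssim\|U(-t,0)\phi\|\to0.$$

For localization, let $u[0]\in\operatorname{Ran}\Pi$. In $\{r>R+2t\}$, finite propagation speed shows that $u[0]$ agrees with the $\tilde P$-evolution of $u[-t]$. By (I),
$$\|\partial u(0)\|_{L^2(r>R+2t)}\lesssim\|u[-t]\|\lesssim e^{-\alpha t}\|u[0]\|.$$

(ii) By (i) and Proposition 8, (E) holds with common constants for the operators $P$ in question and for all $Q\in\mathcal K$. Fix $\tau$ so that $(2\lambda_0,\tau)$ is admissible. Define $j$ using the pair $(\lambda_0,\tau)$. We claim that $j_{P'}(0)=\kappa(Q)$ for all $P'\in\mathcal P$ near a given $Q\in\mathcal K$.

Apply Proposition 10 to $Q$ with the pair $(2\lambda_0,\tau)$. It shows that $U_Q(\tau,0)$ expands a $\kappa(Q)$-dimensional space by more than $2\lambda_0$. By (4) and compactness of its unit sphere, $U_{P'}(\tau,0)$ expands that space by more than $\lambda_0$. So $j_{P'}(0)\ge\kappa(Q)$.

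For data $\phi\in\ker\Pi_Q$, (E) with $T'\to\infty$ bounds the $L^2([0,\tau]\times B)$ norm of the $Q$-solution by $C_BC\|\phi\|$. By (4), the solution map $\mathcal E\to L^2([0,\tau]\times B)$ depends continuously on the operator, in norm. So the corresponding bound for $P'$ is $(C_BC+1)\|\phi\|$. Then (HF) gives $\|U_{P'}(\tau,0)\phi\|\le\lambda_0\|\phi\|$, and $j_{P'}(0)\le\kappa(Q)$. This proves the claim.

By compactness, after decreasing $\eta$ we have $j_{P'}(0)=\kappa(Q)$ whenever $Q\in\mathcal K$ and $d(P',Q)<\eta$. Thus $j_P(s)=j_{P^s}(0)$ is locally constant on $[0,\infty)$, hence constant. Proposition 10 gives the rank and the uniform bounds.

(iii) Apply the same argument to the time reversal on $(-\infty,0]$, and combine the two families as in Theorem 2. For $P\in\mathcal K$ both families can be taken independent of $t$, by (i). ∎

## 7. The two ranks can differ

Take $0\le a\in C_c^\infty(\mathbb R^3)$ with $a\not\equiv0$, and let $Q^{(z)}=\Box+za(x)\partial_t$ for $z\in\mathbb C$. This operator is nontrapping, its time reversal is $Q^{(-z)}$, and zero is never a resonance.

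The operator $k(\omega)$ with kernel
$$a(x)^{1/2}\,\frac{e^{-i\omega|x-y|}}{4\pi|x-y|}\,a(y)^{1/2}$$
is Hilbert–Schmidt and entire in $\omega$. The growing modes and nonzero real resonances of $Q^{(z)}$ correspond to the zeros with $\operatorname{Im}\omega\le0$ of the entire function
$$\mathfrak d(\omega,z)=\det\nolimits_2\big(1-iz\omega k(\omega)\big).$$

Since $\mathfrak d(\omega,0)=1$, the real analytic set $\{\mathfrak d=0\}\subset\mathbb R\times\mathbb C$ has discrete fibres over $\mathbb R$. It therefore has dimension at most one, and its projection to $\mathbb C$ has measure zero. So for almost every $z$, neither $Q^{(z)}$ nor its reversal has a real resonance.

For large real $z_0$, the operator $-\Delta+\gamma^2-z_0\gamma a$ has a negative eigenvalue at $\gamma=1$ and is positive for large $\gamma$. So it has a kernel for some $\gamma>1$, and $Q^{(z_0)}$ has a growing mode. Since $\mathfrak d(0,z_0)=1$, Hurwitz's theorem shows that a growing mode persists for $z$ near $z_0$. For these $z$,
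$$\frac{d}{dt}\|u[t]\|^2=2\operatorname{Re}z\int a|\partial_tu|^2\,dx\ge0,$$
so no nonzero solution decays.

Thus for almost every $z$ near $z_0$, the trichotomy holds with $\operatorname{rank}\Pi^+\ge1$ and $\Pi^-=0$.
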